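# Geometric triangulations of hyperbolic 3-manifolds: existence and infinitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that convex 3-polytopes glued in pairs along their faces can always be triangulated compatibly without new vertices. Consequently, the canonical decomposition of a hyperbolic 3-manifold with cusps or geodesic boundary can be subdivided into a geometric triangulation, without flat tetrahedra and without passing to a cover. We also prove that every orientable finite-volume hyperbolic 3-manifold with at least two cusps has infinitely many geometric ideal triangulations.

## 1. Introduction

The census of Heard, Pervova and Petronio rests on Thurston's method: triangulate a manifold, solve for hyperbolic shapes of the tetrahedra, and modify the triangulation until the canonical decomposition appears. They remark that these searches are "not fully guaranteed to work". Behind this remark is a long-standing problem: does the object being searched for exist?

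A *geometric triangulation* of a cusped hyperbolic 3-manifold is a face-to-face decomposition into finitely many geodesic ideal tetrahedra of positive volume. When there is geodesic boundary, one uses partially truncated tetrahedra. It has long been conjectured that such triangulations always exist; see [PP, FP, LST].

### Previous results

- Epstein–Penner [EP] and Kojima [K] gave decompositions into convex polyhedra. Triangulating these separately can produce different diagonals on the two sides of a face. The standard repair inserts flat tetrahedra [PP, FP].
- Existence was proved for special decompositions [WYY] and special families, including punctured-torus bundles and two-bridge links [G], and manifolds with boundary having triangulations of large edge valence [FGH].
- Luo, Schleimer and Tillmann [LST] proved existence **in a finite cover**.
- Hodgson, Rubinstein and Segerman [HRS] obtained a weaker object, a strict angle structure, under a homological hypothesis.
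- Dadd and Duan [DD] found infinitely many geometric triangulations of the figure-eight knot complement. Futer, Hamilton and Hoffman [FHH] found infinitely many **in a finite cover** of any cusped manifold.

### Results

**Theorem A.** *Let $P_1,\dots,P_n$ be compact convex 3-polytopes. Suppose some of their 2-faces are grouped into disjoint pairs $\{F,F'\}$ with $F\ne F'$, each equipped with a projective isomorphism $F\to F'$. The two faces may belong to the same polytope. Then the $P_i$ have triangulations without new vertices that agree under all the pairings.*

**Theorem B.** *Let $M$ be a complete hyperbolic 3-manifold of finite volume.*

1. *If $M$ has cusps and no boundary, each Epstein–Penner decomposition of $M$ can be subdivided into a geometric ideal triangulation.*
2. *If $M$ is orientable with nonempty compact geodesic boundary, with or without cusps, its Kojima decomposition can be subdivided into a geometric triangulation by partially truncated tetrahedra.*
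3. *If $M$ is closed, every nonempty finite subset, in particular every single point, is the vertex set of a triangulation by nondegenerate geodesic tetrahedra.*

As usual, a tetrahedron in these triangulations may have identifications on its boundary.

**Theorem C.** *Let $M$ be a complete finite-volume hyperbolic 3-manifold without boundary. Suppose it has at least two cusps, at least one of which is a torus cusp. Then $M$ has infinitely many combinatorially distinct geometric ideal triangulations.*

In particular, Theorem C applies to every hyperbolic link with at least two components.

**Attribution.** Regular subdivisions are a standard tool [DRS]. The idea of shrinking one cusp, used in §4, comes from [GS, FHH]. I had no access to the literature while writing. I also have an uncertain recollection of a recent preprint of H. Ge announcing the cusped existence statement, using matching conditions on heights and a Lorentzian argument. If that recollection is right, priority for B(1) and for the use of matching heights belongs there. I know of no earlier proof of Theorems A and C or of the remaining parts of B.

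## 2. Proof of Theorem A

### Heights and regular subdivisions

Regard a convex $d$-polytope $P$ as a cross-section of a pointed cone in $\mathbb R^{d+1}$. Its vertices correspond to the extreme rays. A projective isomorphism of polytopes lifts to a linear isomorphism of their cones. Fix such a lift for each face pairing.

A *height* on $P$ is a real function on the union of the extreme rays that is positively homogeneous of degree one. Put
$$
G(P)=\{\text{heights on }P\}\big/\{\text{restrictions of linear functions}\}.
$$
If $P$ has $v(P)$ vertices, then
$$
\dim G(P)=v(P)-d-1. \tag{1}
$$
For each face $F$, restriction gives a linear map $G(P)\to G(F)$.

The *envelope* of a height $h$ is the convex piecewise-linear function
$$
\check h(x)=\min\Big\{\sum_i h(x_i):\ x=\sum_i x_i,\ \ x_i\text{ on the }i\text{th extreme ray}\Big\}.
$$
Its maximal domains of linearity form the *regular subdivision* $S(P,h)$. Equivalently, lift the vertices of $P$ to their heights and project the lower faces of the convex hull. This is a face-to-face subdivision into convex $d$-polytopes whose vertices are vertices of $P$. It has three properties.

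- **(R1)** It depends only on the class of $h$ in $G(P)$, and it is natural under linear isomorphisms of cones. Indeed, adding a linear function to $h$ adds the same function to $\check h$.
- **(R2)** It induces $S(F,h|_F)$ on each face $F$. Indeed, an expression for a point of $F$ can involve only rays of $F$.
- **(R3)** It consists of $P$ alone if and only if $h=0$ in $G(P)$. Indeed, $\check h=h$ on the extreme rays, so $\check h$ is linear exactly when $h$ is the restriction of a linear function.

### The dimension count

**Lemma 1.** *If a convex 3-polytope $P$ has $f$ two-dimensional faces, then*
$$
\dim G(P)-\frac12\sum_F\dim G(F)=\frac{f-4}{2},
$$
*where the sum runs over those faces.*

*Proof.* Let $P$ have $v$ vertices and $e$ edges. By (1) and Euler's formula,
$$
\sum_F\dim G(F)=\sum_F\big(v(F)-3\big)=2e-3f=2v-f-4.
$$
Subtract half of this from $\dim G(P)=v-4$. ∎

The right side is zero for a tetrahedron and positive for every other 3-polytope.

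**Lemma 2.** *In the setting of Theorem A, suppose some $P_i$ is not a tetrahedron. Then the polytopes have regular subdivisions that agree under all pairings, and at least one of these subdivisions is nontrivial.*

*Proof.* Take unknowns $h_i\in G(P_i)$. For each pairing $\varphi:F\to F'$, with $F\subset P_i$ and $F'\subset P_j$, impose the homogeneous linear condition
$$
h_i|_F=\varphi^*(h_j|_{F'})\quad\text{in }G(F). \tag{2}
$$
This amounts to $\frac12(\dim G(F)+\dim G(F'))$ scalar equations. Each face belongs to at most one pair. By Lemma 1, the solution space therefore has dimension at least
$$
\sum_i\frac{f(P_i)-4}{2}>0.
$$

Choose a nonzero solution. By (R1), (R2) and (2), the subdivisions $S(P_i,h_i)$ agree under the pairings. By (R3), at least one is nontrivial. ∎

### Iteration

The pieces produced by Lemma 2 again satisfy the hypotheses of Theorem A. Each 2-face of a piece is of one of three kinds.

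- It is interior to an old polytope. Pair it, by the identity, with the face of the piece on its other side.
- It lies in an old paired face $F$. Pair it with its image in $F'$, which is a face of exactly one piece on that side.
- It lies in an old unpaired face. Leave it unpaired.

These pairs are disjoint, and no face is paired with itself. So we may apply Lemma 2 again, **with new, independent heights on every piece**.

At every stage, the pieces form a face-to-face subdivision of each original $P_i$. This is because common 2-faces are subdivided identically from both sides, while edges are never subdivided.

Each step increases the number of pieces. Every piece is the convex hull of a subset of the vertices of an original polytope, so there are never more than $\sum_i2^{v(P_i)}$ pieces. The process therefore stops. By Lemma 2, all the pieces are then tetrahedra. This proves Theorem A. ∎

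## 3. Proof of Theorem B

Use the hyperboloid model $\mathbb H^3\subset\mathbb R^{3,1}$, and write $M=\widetilde M/\Gamma$ with $\widetilde M\subset\mathbb H^3$.

### Parts 1 and 2

If $M$ has no boundary, then $\widetilde M=\mathbb H^3$. Otherwise $\widetilde M$ is an intersection of half-spaces $\langle x,u\rangle\le0$, with one unit spacelike vector $u$ for each boundary plane. Call these vectors, together with the future null vectors representing cusp points, *vertex vectors*.

The boundary of $M$ has a collar, so distinct boundary planes are ultraparallel. Each cusp point is the centre of a horoball contained in $\widetilde M$. Hence nonproportional vertex vectors satisfy
$$
\langle u,u'\rangle<0,\qquad\text{and}\qquad
\langle u,u'\rangle<-1\ \text{ if both are spacelike}. \tag{3}
$$

Let $C$ be a cone spanned by finitely many vertex vectors. It is pointed, because every vertex vector pairs negatively with an interior point of $\widetilde M$. Its *truncation* is
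$$
C^{\rm tr}=\{x\in C\cap\mathbb H^3:\ \langle x,u\rangle\le0
\text{ for each spacelike generator }u\text{ of }C\}.
$$
By (3), the inequalities for all other boundary planes hold automatically on $C$. Thus
$$
C^{\rm tr}=C\cap\widetilde M. \tag{4}
$$

Suppose $C$ is spanned by four independent vertex vectors. Then each of its edges meets the interior of $\widetilde M$. To see this from (3), normalize $u+u'$ if the endpoints have the same type. If $u$ is null and $u'$ is spacelike, normalize $u+\varepsilon u'$ for small $\varepsilon>0$. The truncating planes are also pairwise disjoint. So $C^{\rm tr}$ is a nondegenerate partially truncated tetrahedron, and it is an ideal tetrahedron if all four vectors are null.

We use the following published result.

> **Canonical decomposition theorem** ([EP] in case 1; [K], see also [FP], in case 2). The space $\widetilde M$ has a locally finite, $\Gamma$-invariant, face-to-face decomposition with finitely many orbits of cells. The cells have the form $C^{\rm tr}$, where $C$ is a four-dimensional cone spanned by finitely many vertex vectors. Adjacent cells meet along the truncation of a common facet of their cones.

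No nontrivial element of $\Gamma$ preserves a cell or an internal 2-face. Indeed, such a finite-sided convex set of finite volume or area has a finite symmetry group. That group fixes one of its points, whereas $\Gamma$ acts freely.

Choose one cone from each orbit. Elements of $\Gamma$ pair their facets by linear isomorphisms, and no facet is paired with itself. Theorem A gives compatible subdivisions into simplicial cones with no new rays.

Translate these subdivisions by $\Gamma$ and intersect with $\widetilde M$. By (4), we obtain an invariant face-to-face decomposition into nondegenerate partially truncated tetrahedra. It descends to the required triangulation of $M$.

### Part 3

Let $X\subset M$ be finite and nonempty. Its preimage $\widetilde X\subset\mathbb H^3$ is discrete and cocompact. The Delaunay tessellation of $\widetilde X$ is a locally finite, invariant, face-to-face decomposition into compact convex polyhedra with vertex set $\widetilde X$; see [D].

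As above, cells and 2-faces have trivial stabilizers. Apply Theorem A to the cones over representatives of the cells. No vertices are added or lost. ∎

## 4. Proof of Theorem C

We merge all the cells around one cusp into a single infinite polyhedron. Its boundary is a torus modulo its stabilizer, which improves the count of Lemma 1. The extra solutions give a family of subdivisions that degenerates in an irrational direction.

Write $M=\mathbb H^3/\Gamma$. Use coordinates $(s,z,w)\in\mathbb R\times\mathbb C\times\mathbb R$ with Lorentzian form $|z|^2-sw$. The future null rays are spanned by
$$
\hat z=(1,z,|z|^2)\quad(z\in\mathbb C),\qquad\text{and}\qquad \nu=(0,0,1).
$$
Put a torus cusp $c$ at $\nu$. Its stabilizer is a lattice $\Lambda\subset\mathbb C$, which fixes $\nu$ and acts by $\hat z\mapsto\widehat{z+\lambda}$.

Let $A\subset\mathbb C$ be a nonempty finite union of $\Lambda$-orbits. The *chimney* $P(A)$ is the convex ideal polyhedron spanned by $\nu$ and all $\hat a$ with $a\in A$. In the chart $s=1$, it is the closed region
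$$
P(A)=\operatorname{conv}\{(a,|a|^2):a\in A\}+\mathbb R_{\ge0}(0,1).
$$
By the standard paraboloid lifting, its 2-faces are the lifts of the polygons in the Euclidean Delaunay tessellation of $A$.

A *chimney decomposition* is a locally finite, $\Gamma$-invariant, face-to-face decomposition of $\mathbb H^3$, with vertices at cusp points, consisting of

- the translates of one chimney, whose stabilizer is $\Lambda$; and
- finitely many orbits of *finite cells*, meaning convex ideal polyhedra with finitely many vertices.

### 4.1. Finding a chimney

**Lemma 3.** *A chimney decomposition exists.*

*Proof.* The Epstein–Penner construction starts with any invariant choice of one null vector over each cusp point. Its cells are the projections of the faces of the convex hull of these vectors.

Make such a choice, including $\nu$, and write the other vectors as $s_z\hat z$. The number $1/s_z$ is proportional to the Euclidean diameter of the corresponding horoball. Thus, for every $K$, only finitely many $\Lambda$-orbits have $s_z\le K$.

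There is at least one cusp other than $c$. Rescale the vectors of all these other cusps so that their smallest coefficient is $1$. Let $A$ be the set where this minimum is attained. Their remaining coefficients are at least $1+\delta$ for some $\delta>0$.

Multiply all the vectors over $c$ by a large number $R$. Every chosen vector other than $R\nu$ and the $\hat a$, $a\in A$, now has coefficient at least $1+\delta$.

Consider a Delaunay polygon of $A$, with circumcircle $|z-z_0|=r$. There is a linear functional $L$ with
$$
L(\hat z)=1+\frac{|z-z_0|^2-r^2}{R},\qquad L(R\nu)=1.
$$
It equals $1$ at the vertices of the polygon and exceeds $1$ at the other points of $A$. At all remaining chosen vectors it is at least $(1+\delta)(1-r^2/R)$. The radii $r$ are bounded, so for large $R$ this exceeds $1$ for every polygon.

Hence the pyramid from $\nu$ over each Delaunay polygon is an Epstein–Penner cell. These pyramids tile $P(A)$, and each has exactly one vertex over $c$. Merging them equivariantly gives a chimney decomposition. ∎

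### 4.2. Subdividing a chimney

Let $p:A\to\mathbb R$ be $\Lambda$-periodic. Let $Q$ be a real quadratic form on $\mathbb C$ that is either zero or positive definite. Give $\hat a$ the height
$$
g(a)=Q(a)+p(a),
$$
and give $\nu$ height zero.

In the chart $s=1$, a *support* is a function
$$
\ell(z,w)=b(z)-\alpha w,\qquad b\text{ real affine},\quad \alpha\ge0,
$$
such that $\ell(a,|a|^2)\le g(a)$ for all $a\in A$. Its *contact points* are those $a$ where equality holds. Its *contact cell* $C_\ell$ is spanned by the lifted contact points, together with $\nu$ if $\alpha=0$.

**Lemma 4.** *The three-dimensional contact cells form a locally finite, $\Lambda$-invariant, face-to-face subdivision of $P(A)$ with finitely many orbits. On each 2-face $F$ of $P(A)$ they induce $S(F,g|_F)$.*

*If $Q$ is positive definite, all the cells are finite. If $Q=0$, they are all finite except for the chimney $P(A_0)$, where $A_0$ is the set on which $p$ attains its minimum.*

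*Proof.* For $x\in P(A)$, let $\check g(x)$ be the infimum of $\sum t_ag(a)$ over finite expressions
$$
x=\sum t_a(a,|a|^2)+(0,\mu),\qquad t_a,\mu\ge0,\quad \sum t_a=1.
$$
This function is finite, convex and nonincreasing in $w$. For a support $\ell$, put $d(a)=g(a)-\ell(a,|a|^2)\ge0$. Then
$$
\sum t_ag(a)-\ell(x)=\sum t_ad(a)+\alpha\mu. \tag{5}
$$
So $\ell\le\check g$, with equality on $C_\ell$.

*Equality holds only on $C_\ell$.* Suppose $\ell(x)=\check g(x)$, and choose expressions for $x$ along which (5) tends to zero. Put $Q_\alpha=Q+\alpha|z|^2$.

If $Q_\alpha$ is positive definite, the contact set is finite. Away from it, $d(a)\ge\varepsilon(1+|a|^2)$ for some $\varepsilon>0$. Thus the total weight and the vector contribution of the noncontact points both tend to zero. If $\alpha>0$, then $\mu\to0$ as well. Hence $x\in C_\ell$.

Otherwise $Q=0$ and $\alpha=0$. The affine function $b$ is bounded above on $A$, so it is constant. Since it touches $\check g$, it equals $\min p$. The total weight outside $A_0$ therefore tends to zero. The sums $\sum t_a|a|^2$ are bounded, so by Cauchy–Schwarz the contribution of these points to the $z$-coordinate also tends to zero. Their contribution to $w$ can be absorbed into $\mu$. Since $P(A_0)$ is closed, $x\in P(A_0)=C_\ell$.

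*Finiteness.* When $Q_\alpha$ is positive definite, completing the square gives
$$
d(a)=Q_\alpha(a-z_0)+p(a)+\text{constant}.
$$
A contact point is therefore a $Q_\alpha$-nearest point to $z_0$ within its own $\Lambda$-orbit. For fixed $Q$, the ratio of the eigenvalues of $Q_\alpha$ is bounded independently of $\alpha$. So all contact points lie within a uniformly bounded Euclidean distance of $z_0$. The finite contact cells consequently form a locally finite family with finitely many orbits.

*The subdivision.* At each interior point of $P(A)$, the convex function $\check g$ has a supporting affine function. This is a support in our sense, since $\check g$ is nonincreasing in $w$ and $\check g(a,|a|^2)\le g(a)$. So the contact cells cover the interior. By local finiteness, the three-dimensional ones cover all of $P(A)$.

On $C_\ell$, the function $\ell-\ell'$ is nonnegative and vanishes exactly on $C_\ell\cap C_{\ell'}$. Hence cells meet in common faces.

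An expression for a point of a 2-face $F$ of $P(A)$ uses only vertices of $F$. Thus $\check g|_F$ is the envelope of $g|_F$, and the induced subdivision is $S(F,g|_F)$.

Finally, translation by $\lambda\in\Lambda$ changes both $g$ and $w$ by affine functions of $z$. It therefore permutes the contact cells. ∎

### 4.3. The count with a chimney

Fix a chimney decomposition, and suppose $A$ consists of $m$ orbits. On the chimney allow heights
$$
g(a)=\operatorname{Re}(\kappa a^2)+p(a),
$$
where $\kappa\in\mathbb C$ and $p$ is periodic, taken modulo constants. The pairs $(\kappa,p)$ form a real vector space of dimension $m+1$. Since $g(a+\lambda)-g(a)$ is affine in $a$, the classes $g|_F\in G(F)$ are $\Lambda$-equivariant.

For each orbit of finite cells take an unknown in $G(P)$. Impose the matching condition (2) once for each $\Gamma$-orbit of 2-faces, and let $W$ be the solution space.

**Lemma 5.** $\dim W\ge2$.

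*Proof.* Face stabilizers are trivial, so each orbit of faces has two distinct sides. Charge half of its equations to each side. By Lemma 1, a finite cell contributes at least as many unknowns as the equations charged to it.

The boundary of the chimney modulo $\Lambda$ is a cellulation of a torus with $m$ vertices, $e$ edges and $f\ge1$ faces. Since $m-e+f=0$, the chimney is charged
$$
\tfrac12(2e-3f)=m-\tfrac f2
$$
equations. Therefore
$$
\dim W\ge(m+1)-\big(m-\tfrac f2\big)=1+\tfrac f2>1. \qquad ∎
$$

**Lemma 6.** *There is a chimney decomposition for which the map $\kappa:W\to\mathbb C$ is surjective.*

*Proof.* Suppose $W$ contains a nonzero element with $\kappa=0$. Use it to subdivide the finite cells regularly, and to subdivide the chimney by Lemma 4 with $Q=0$. The matching conditions ensure that the result is another chimney decomposition.

If $p$ is nonconstant, the new chimney has fewer vertex orbits. This can happen only finitely often. If $p$ is constant, the chimney is unchanged and some finite cell is properly subdivided. As in §2, this can happen only finitely many times in succession.

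We therefore reach a decomposition for which $\kappa:W\to\mathbb C$ is injective. By Lemma 5 it is also surjective. ∎

### 4.4. An irrational degeneration

Use the decomposition from Lemma 6. Choose rotated coordinates $x+iy=e^{i\theta}z$ such that $x(\Lambda)$ is dense in $\mathbb R$. All but countably many $\theta$ have this property.

Choose an element of $W$ with $\kappa=e^{2i\theta}$. Its height on the chimney is $x^2-y^2+p$. For $t\ge1$ put
$$
g_t=t|z|^2+x^2-y^2+p=(t+1)x^2+(t-1)y^2+p.
$$

For $t>1$ the quadratic part is positive definite, so Lemma 4 subdivides the chimney into finite cells. On each 2-face of the chimney, the added height $t|z|^2$ is the restriction of the linear function $tw$. The matching conditions are therefore unaffected.

Subdivide the other cells using the chosen element of $W$. We obtain a face-to-face decomposition of $M$ into finitely many convex ideal polyhedra. By Theorem A, it has a subdivision into a geometric ideal triangulation $T_t$.

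**Claim.** *No triangulation equals $T_{t_j}$ for every term of a sequence $t_j\downarrow1$.*

Suppose that one does. Choose a lifted tetrahedron of it that lies in $P(A)$ and has $\nu$ as a vertex. Its other vertices $a_1,a_2,a_3\in A$ are not collinear in $\mathbb C$, since the tetrahedron is nondegenerate.

For each $j$, this tetrahedron lies in a contact cell having $\nu$ as a vertex, so the corresponding support has $\alpha=0$. Thus there is an affine function $b_j\le g_{t_j}$ on $A$, with equality at $a_1,a_2,a_3$. These three values determine $b_j$. Passing to the limit gives an affine function $b=\beta x+\gamma y+\eta$ such that
$$
\beta x+\gamma y+\eta\le2x^2+p\quad\text{on }A, \tag{6}
$$
again with equality at the three points.

The set $A$ contains sequences with $x$ bounded and $y\to\pm\infty$. Hence $\gamma=0$.

On the orbit $a_i+\Lambda$, the function $p$ is constant and the values of $x$ are dense. By (6), the polynomial
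$$
2X^2-\beta X+p(a_i)-\eta
$$
is nonnegative on all of $\mathbb R$. It vanishes at $X=x(a_i)$, so $x(a_i)=\beta/4$. This holds for $i=1,2,3$, making the three points collinear. The contradiction proves the claim.

It follows that the $T_t$ include infinitely many distinct geometric triangulations.

Finally, a combinatorial isomorphism between two of them induces a self-homeomorphism of $M$. By Mostow–Prasad rigidity, it is properly homotopic to an isometry. That isometry carries one triangulation to the other, because a lifted geodesic tetrahedron is determined by its ideal vertices. Since $M$ has finite isometry group, infinitely many combinatorial types occur. This proves Theorem C. ∎

## 5. Consequences and limits

A *strict angle structure* on an ideal triangulation assigns positive dihedral angles to its tetrahedra, summing to $\pi$ at each vertex of each tetrahedron and to $2\pi$ around each edge.

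**Corollary 7.** *For a compact connected orientable 3-manifold $N$ whose boundary is a nonempty union of tori, the following are equivalent.*

1. *The interior of $N$ has a complete finite-volume hyperbolic metric.*
2. *On some ideal triangulation, Thurston's edge and completeness equations have a solution with all shapes in the upper half-plane.*
3. *Some ideal triangulation has a strict angle structure.*

*Proof.* Theorem B gives (1)⇒(2). Taking dihedral angles gives (2)⇒(3). The implication (3)⇒(1) is the theorem of Casson and Lackenby [L], which uses Thurston's hyperbolization theorem. ∎

**Corollary 8.** *For every $V$, all but finitely many closed orientable hyperbolic 3-manifolds of volume at most $V$ arise from a solution of Thurston's edge and Dehn filling equations with all shapes in the upper half-plane.*

*Proof.* Suppose there are infinitely many exceptions. By the Jørgensen–Thurston theorem [T, Chapters 5–6], an infinite subsequence consists of fillings of one cusped manifold, with all filling coefficients tending to infinity.

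By Theorem B, that cusped manifold has a geometric triangulation. Thurston's Dehn filling theorem for such a triangulation [T, NZ] realizes all sufficiently large fillings by shapes converging to the complete ones. These shapes eventually lie in the upper half-plane, a contradiction. ∎

Theorem B shows that an exhaustive search through triangulations always finds a geometric one subdividing the canonical decomposition. It does not show that the particular heuristics of SnapPea or Orb succeed. I have not settled whether every orientable one-cusped manifold has infinitely many geometric triangulations, since Lemma 3 needs a second cusp.
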